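\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\FA}{FA}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\Fill}{Fill}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
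\setlist[enumerate]{label=(\roman*),leftmargin=2.5em}

\title[Optimal Filling of Surfaces in Rank Two]{Optimal Filling of Surfaces in CAT(0) Spaces of Asymptotic Rank Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C23, 49Q15, 20F65}
\keywords{isoperimetric gap, CAT(0) space, asymptotic rank, filling volume, padded partition}

\begin{document}

\begin{abstract}
Let $X$ be a complete $\CAT(0)$ space of asymptotic rank at most two. We prove that every Lipschitz map $f$ from a closed oriented surface of genus $g$ to $X$ extends to a Lipschitz map $F$ on a handlebody with
$$
  \Vol(F)\le C_X\log(e+g)\Area(f).
$$
In particular, two-spheres satisfy a linear isoperimetric inequality, which settles a question left open by Dru\c{t}u, Lang, Papasoglu and Stadler. Integral two-cycles of mass $m$ have fillings of mass at most $C_Xm\log(e+m)$. Both logarithms are optimal.
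\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

For a Lipschitz map $f$ from a compact surface or three-manifold to a metric space, let $\Area(f)$ or $\Vol(f)$ be the Hausdorff measure of its image, counted with multiplicity. An \emph{asymptotic subset} of a metric space $X$ is a Gromov--Hausdorff limit of rescaled subsets $r_i^{-1}A_i$, with $A_i\subset X$ and $r_i\to\infty$. The \emph{asymptotic rank} of $X$ is the supremum of all $n$ such that some asymptotic subset contains a bi-Lipschitz copy of a compact subset of $\R^n$ of positive measure \cite{WengerRank}. For a proper cocompact $\CAT(0)$ space it is the largest dimension of a flat.

Gromov conjectured that in a proper cocompact $\CAT(0)$ space, cycles of dimension at least the rank satisfy a linear isoperimetric inequality \cite[\S6.B$_2$]{GromovAI}. For curves, a sharp form of this gap holds without cocompactness: a quadratic inequality for long curves with a constant below the Euclidean value $1/(4\pi)$ forces a linear one \cite{WengerSharp}. In higher dimensions, Wenger showed that $k$-cycles of mass $m$ in a $\CAT(0)$ space of asymptotic rank at most $k$ have fillings of mass $o(m^{1+1/k})$ \cite{WengerRank}.

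Dru\c{t}u, Lang, Papasoglu and Stadler proved a gap theorem for two-spheres.

\begin{theorem}[\cite{DLPS}]\label{thm:dlps}
For a proper $\CAT(0)$ space $X$, the following are equivalent.
\begin{enumerate}
\item There is $c<1/(6\sqrt\pi)$ such that every Lipschitz two-sphere of sufficiently large area $A$ bounds a Lipschitz three-ball of volume at most $cA^{3/2}$.
\item For every $\delta>0$ there is $C(\delta)$ such that every Lipschitz two-sphere of area $A$ bounds a Lipschitz three-ball of volume at most $C(\delta)A^{1+\delta}$.
\item The asymptotic rank of $X$ is at most two.
\end{enumerate}
\end{theorem}

They also filled surfaces of genus $g$ by handlebodies of volume $C(g,\delta)A^{1+\delta}$. Lang, Stadler and Urech obtained the exponent $1+\delta$ for general cycles in asymptotic rank two, assuming that $X$ has finite asymptotic Nagata dimension, and asked whether that assumption can be dropped \cite{LSU}. Under the same assumption, Peteranderl recently reached the linear bound.

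\begin{theorem}[\cite{Peteranderl}]
In a complete $\CAT(0)$ space of finite asymptotic Nagata dimension, compactly supported integral cycles of dimension at least the asymptotic rank satisfy a linear isoperimetric inequality.
\end{theorem}

The dimension hypothesis cannot simply be deleted. For every $\nu\ge2$, Stadler constructed a $\CAT(0)$ space of asymptotic rank $\nu$ in which integral $\nu$-cycles satisfy no linear inequality \cite{Stadler}. This leaves the following question, which was left open in \cite[Section~1.1]{DLPS}.

\begin{question}\label{q:main}
Do Lipschitz two-spheres in a $\CAT(0)$ space of asymptotic rank at most two satisfy a linear isoperimetric inequality? That is, can one take $\delta=0$ in Theorem~\ref{thm:dlps}?
\end{question}

\subsection{Main Result}

\begin{theorem}[Filling of surfaces]\label{thm:main}
Let $X$ be a complete $\CAT(0)$ space of asymptotic rank at most two. There is $C_X>0$ such that, for every handlebody $H$ of genus $g\ge0$, every Lipschitz map $f:\partial H\to X$ has a Lipschitz extension $F:H\to X$ with
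\begin{equation}\label{eq:main}
  \Vol(F)\le C_X\log(e+g)\Area(f).
\end{equation}
\end{theorem}

No properness, cocompactness or dimension bound is assumed. The case $g=0$ gives the exact analogue of the gap theorem for curves.

\begin{corollary}\label{cor:gap}
Question~\ref{q:main} has a positive answer. For a proper $\CAT(0)$ space, the conditions of Theorem~\ref{thm:dlps} are equivalent to a linear isoperimetric inequality for Lipschitz two-spheres.
\end{corollary}

Indeed, (iii) implies the linear inequality by Theorem~\ref{thm:main}, and the linear inequality implies (i).

For cycles with no control on the genus, the same method improves Wenger's bound $o(m^{3/2})$ as follows. We write $\M$ for the mass of an integral current and $\Fill(T)$ for the infimal mass of an integral current with boundary $T$.

\begin{theorem}\label{thm:currents}
Let $X$ be as in Theorem~\ref{thm:main}. There is $C_X>0$ such that every integral two-cycle $T$ in $X$ satisfies
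$$
  \Fill(T)\le C_X\,\M(T)\log\bigl(e+\M(T)\bigr).
$$
\end{theorem}

Both estimates have the optimal order.

\begin{theorem}\label{thm:sharp}
There are a proper $\CAT(0)$ space $X$ of asymptotic rank at most two and Lipschitz maps $f_i:Y_i\to X$ from closed oriented surfaces of genus $g_i\to\infty$ with the following property. We have $\Area(f_i)=4\pi(g_i-1)$, and every filling of $f_i$, by an oriented three-manifold or by an integral current, has volume at least
$$
  \frac{\log g_i}{6\pi}\Area(f_i).
$$
\end{theorem}

The failure of the linear inequality is Stadler's result. We include an example because we need the rate. Our sharp estimates concern two-dimensional cycles only, and we do not settle Gromov's conjecture for cocompact spaces in general.

\subsection{Proof Structure}

The cutting procedure is adapted from Zhang's logarithmic estimate for simplicial volume \cite{Zhang}. He uses a local cardinality bound to find padded cores that carry half of a given set. The cores have disjoint neighborhoods, so he can slice along the distance to each core and add the resulting inequalities, losing only the logarithm of the cardinality. We apply this to the surface being filled, in three steps.

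First, on a Riemannian surface $\Sigma$ of genus $g$, we find at every scale $R$ a subsurface $P$ that has components of diameter at most $R$, carries a quarter of the area, and satisfies
\begin{equation}\label{eq:intro-cut}
  \length(\partial P)\lesssim\frac{\log(e+g)}{R}\Area(\Sigma).
\end{equation}
The cardinality bound comes from the fact that $\Sigma$ becomes planar after the removal of $6g$ minimizing geodesics.

Second, we fix $p\in X$ and push loops radially toward $p$. The radial direction uses up one of the two dimensions allowed by the rank. We show that a loop of diameter at most $R$, once pushed by a distance comparable to $R$, bounds a disc of area \emph{linear} in its length. A similar drop in rank occurs for the transverse spaces of \cite{CapraceLytchak}.

Third, we push the outermost part of the surface inward by a distance comparable to $R\asymp\log(e+g)$, remove $P$, and cap off the boundary loops. By \eqref{eq:intro-cut}, the caps have much less area than $P$. The volume spent is at most a constant times $R$ times the area saved, and the genus does not increase. Repeating until the surface reaches $p$ proves \eqref{eq:main}.

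\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects facts about Lipschitz fillings. Padded cores and the cutting lemma are treated in Section~\ref{sec:cores}, and projected loops in Section~\ref{sec:loops}. Theorems~\ref{thm:main}, \ref{thm:currents} and~\ref{thm:sharp} are proved in Sections~\ref{sec:surfaces}, \ref{sec:currents} and~\ref{sec:sharp}, respectively.

\section{Lipschitz fillings and radial projections}\label{sec:prelim}

\subsection{Notation}

Throughout, $X$ is a complete $\CAT(0)$ space with a fixed point $p$; see \cite{BH} for background. Balls $B(x,r)$, neighborhoods $\cN_r(A)$ and convex hulls are closed. Manifolds are smooth, compact and oriented, but may be disconnected. A \emph{loop} is a closed Lipschitz curve.

The nearest-point projection onto a closed convex subset of $X$ is $1$-Lipschitz. Put $b=d(p,\cdot)$, and for $s\ge0$ let $\pi_s$ be the projection onto $B(p,s)$. Then
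$$
  b\circ\pi_s=\min\{b,s\},\qquad
  \pi_s\circ\pi_t=\pi_{\min\{s,t\}},\qquad
  d(\pi_sx,\pi_tx)\le|s-t|.
$$

For a loop $\gamma$, let $\FA(\gamma)$ be the infimal area of a Lipschitz disc with boundary $\gamma$. By projecting, we may take the disc in the convex hull of $\gamma$. The number $\FA(\gamma)$ is invariant under reparametrization and subadditive when $\gamma$ is subdivided by chords. For a Lipschitz map $f$ on a closed surface $\Sigma$, let $\FV(f)$ be the infimal volume of a Lipschitz extension of $f$ to a three-manifold with boundary $\Sigma$.

\subsection{Metric differentials and homotopies}

We use the following results.
\begin{enumerate}[label=(F\arabic*)]
\item A Lipschitz map $\varphi$ from a domain in $\R^n$ to a metric space has, at almost every $x$, a seminorm $|d\varphi_x|$ with
$$
  d(\varphi(y),\varphi(z))=|d\varphi_x|(y-z)+o(|y-x|+|z-x|).
$$
The volume of $\varphi$ is the integral of the Jacobian of $|d\varphi_x|$, which vanishes where $|d\varphi_x|$ is degenerate. If $|d\varphi_x|$ is a norm on a set of positive measure, then $\varphi$ is bi-Lipschitz on a compact set of positive measure \cite{Kirchheim}.
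\item If the target is $\CAT(0)$, then almost everywhere $|d\varphi_x|$ is either degenerate or a Euclidean norm \cite[Lemma~4.3]{WengerInfinity}.
\item Every $1$-Lipschitz map from a subset of $\R^2$ to a complete $\CAT(0)$ space has a $1$-Lipschitz extension to $\R^2$ \cite{LangSchroeder}.
\end{enumerate}

\begin{lemma}[Homotopy estimates]\label{lem:homotopy}
Let $\Sigma$ be a closed surface.
\begin{enumerate}
\item A loop of length $\ell$ and diameter at most $\rho$ bounds a disc of area at most $\rho\ell\,$ in its convex hull. In particular, $\FA\le\ell^2$.
\item If $f:\Sigma\to X$ has image in a ball of radius $\rho$, then $f$ has a Lipschitz null-homotopy of volume at most $\rho\Area(f)$. Hence $\FV(f)\le\rho\Area(f)$.
\item If $f:(\Sigma,h)\to X$ is $1$-Lipschitz, then $f$ and $\pi_s\circ f$ are joined by a Lipschitz homotopy of volume at most $\int_\Sigma(b\circ f-s)_+\,d\Area_h$.
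\item The geodesic homotopy between two $\lambda$-Lipschitz maps on a Riemannian $j$-manifold $M$, at distance at most $\delta$ from each other, has volume at most $\delta\lambda^j\Vol(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (F2), the Jacobian of a homotopy $H(x,t)$ is almost everywhere at most the speed of $H(x,\cdot)$ times the Jacobian of $H(\cdot,t)$. For (i) and (ii), use the geodesic contraction to a point, which consists of $1$-Lipschitz maps. A constant map extends over a union of handlebodies with volume zero. For (iii), use $H(x,t)=\pi_t(f(x))$ with $t\ge s$; its speed vanishes for $t>b(f(x))$. In (iv), each $H(\cdot,t)$ is $\lambda$-Lipschitz by convexity of the metric.
\end{proof}

\subsection{Approximation}

Let $Q\subset\R^2$ be an equilateral triangle with unit sides, and let $\varphi$ be a $\lambda$-Lipschitz map from $Q$ to a metric space. Subdivide $Q$ into $N^2$ equilateral triangles. On each of them, let $q_N$ be the quadratic form whose value on each edge vector is the squared distance between the images of its endpoints. This form is positive semidefinite, and $q_N\le2\lambda^2|\cdot|^2$. Let $a_N(\varphi)$ be the area of $Q$ with respect to $q_N$. It is the sum of the areas of the Euclidean comparison triangles.

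\begin{lemma}[Comparison area]\label{lem:discrete}
\leavevmode
\begin{enumerate}
\item If $|d\varphi_x|$ is degenerate or Euclidean for almost every $x$, then $a_N(\varphi)\to\Area(\varphi)$.
\item If the target is $X$, there is a map $\varphi_N$ from $Q$ to the convex hull of $\varphi(Q)$ that agrees with $\varphi$ at the vertices, maps edges to constant-speed geodesics, and is $1$-Lipschitz for $q_N$ on each small triangle. Moreover,
$$
  \FA(\varphi|_{\partial Q})\le a_N(\varphi)+12\lambda^2/N.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
A degenerate seminorm on $\R^2$ is the absolute value of a linear form. Thus in (i), $|d\varphi_x|^2$ is a quadratic form almost everywhere, and (F1) gives $q_N\to|d\varphi|^2$ almost everywhere. Apply dominated convergence.

For (ii), the $\CAT(0)$ inequality says that the prescribed map on the boundary of each comparison triangle is $1$-Lipschitz. Extend it by (F3). The curves $\varphi|_{\partial Q}$ and $\varphi_N|_{\partial Q}$ differ by $3N$ loops of length at most $2\lambda/N$, which we fill by Lemma~\ref{lem:homotopy}(i).
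\end{proof}

\begin{lemma}[Riemannian majorants]\label{lem:majorant}
Let $f:\Sigma\to X$ be a Lipschitz map on a closed surface, let $D$ be either $\Sigma$ or a smooth closed disc in $\Sigma$, and let $\delta>0$. There are a smooth metric $h$ on $\Sigma$ and a $1$-Lipschitz map $f'$ from $(\Sigma,h)$ to the convex hull of $f(\Sigma)$ such that:
\begin{enumerate}
\item $\Area_h(D)\le\Area(f|_D)+\delta$ and $\length(f'|_{\partial D})\le\length(f|_{\partial D})$;
\item $d(f,f')\le\delta$, the geodesic homotopy from $f$ to $f'$ has volume at most $\delta$, and its restriction over $\partial D$ has area at most $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a smooth triangulation with $D$ as a subcomplex, and apply Lemma~\ref{lem:discrete} on every face. The resulting maps $f_N$ are uniformly Lipschitz and converge uniformly to $f$. For large $N$, Lemma~\ref{lem:homotopy}(iv) gives (ii) for $f'=f_N$, and the $q_N$-area of $D$ is less than $\Area(f|_D)+\delta$. The curve $f_N|_{\partial D}$ is a polygon inscribed in $f|_{\partial D}$, so it is no longer.

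Choose a smooth metric $h_0\ge q_N$ and a smooth function $\chi:\Sigma\to[0,1]$ that vanishes near the edges of the subdivision. Put
$$
  h=\chi q_N+(1-\chi)h_0+\eps h_0 .
$$
Then $h$ is smooth and $h\ge q_N$, so $f'$ is $1$-Lipschitz. The area bound holds when $\eps$ is small and $\chi=1$ outside a set of small area.
\end{proof}

\subsection{Handlebodies}

The topology of a three-dimensional filling does not affect its volume. The following Hurewicz argument is well known; compare \cite[Appendix~2]{GromovFilling} and \cite{White}.

\begin{lemma}\label{lem:handlebody}
Let $H$ be a handlebody and $W$ a three-manifold with $\partial W=\partial H=\Sigma$. If $F:W\to X$ is Lipschitz, then $F|_\Sigma$ has a Lipschitz extension to $H$ of volume $\Vol(F)$.
\end{lemma}

\begin{proof}
Choose meridian discs that cut $H$ into a ball $B$. Triangulate $W$ so that their boundaries lie in the one-skeleton, and let $\Delta_1,\dots,\Delta_n$ be the oriented tetrahedra. Form a two-complex $K$ by attaching to the two-skeleton of $W$ the meridian discs and a cone over the one-skeleton. Then $K$ is simply connected, and by geodesic coning $F$ extends from the two-skeleton to a Lipschitz map $K\to X$.

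The natural map $\partial B\to K$ represents $[\Sigma]=\sum_i[\partial\Delta_i]$ in $H_2(K)=\pi_2(K)$. It therefore extends to a map into $K$ from $B$ minus $n$ disjoint open balls, sending the $i$th inner sphere to $\partial\Delta_i$ by a bi-Lipschitz homeomorphism. Since $K$ is a finite polyhedron, this extension can be taken Lipschitz. Compose with $K\to X$, and fill the $i$th ball by $F|_{\Delta_i}$. The result descends to $H$. The part that factors through $K$ has volume zero.
\end{proof}

\section{Padded cores and cluster slicing}\label{sec:cores}

The first lemma is a version for measures of \cite[Lemma~5.1]{Zhang}. The random partition goes back to Calinescu, Karloff and Rabani \cite{CKR}; see also \cite{MendelNaor}.

\begin{lemma}[Local padded cores]\label{lem:cores}
Let $Y$ be a finite subset of a metric space, and let $R>0$ and $J\ge3$. Suppose that every ball of radius $3R$ contains at most $J$ points of $Y$. Let $\mu$ be a finite Borel measure concentrated on $\cN_{R/2}(Y)$. Then there are finitely many closed sets of diameter at most $4R$, at mutual distances at least $R/(2\log J)$, whose union carries at least half of $\mu$.
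\end{lemma}

\begin{proof}
Put $\sigma=R/(4\log J)\le R/4$. Choose $\rho\in[R,2R]$ and an order $\prec$ on $Y$, uniformly and independently. For $y\in Y$, set
$$
  K_y=\{x: d(x,y)\le\rho-\sigma\text{ and }d(x,y')\ge\rho+\sigma\text{ for all }y'\prec y\}.
$$
These closed sets have diameter at most $4R$ and mutual distances at least $2\sigma$.

Fix $x\in\cN_{R/2}(Y)$ and let $n(t)=\#(Y\cap B(x,t))$. Then $1\le n(t)\le J$ for $R-\sigma\le t\le2R+\sigma$. If the first point $y$ of $Y\cap B(x,\rho+\sigma)$ lies in $B(x,\rho-\sigma)$, then $x\in K_y$. Given $\rho$, the probability that $x$ lies in no $K_y$ is thus at most
$$
  1-\frac{n(\rho-\sigma)}{n(\rho+\sigma)}\le\log n(\rho+\sigma)-\log n(\rho-\sigma).
$$
The average of the right side over $\rho$ is
$$
  \frac1R\int_{2R-\sigma}^{2R+\sigma}\log n-\frac1R\int_{R-\sigma}^{R+\sigma}\log n
  \le\frac{2\sigma\log J}{R}=\frac12 .
$$
Integrate against $\mu$ and choose a suitable outcome.
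\end{proof}

We also use the theorem of Klein, Plotkin and Rao \cite{KPR,FT} in the following form. There is an absolute constant $c_1\in(0,1)$ such that, for every finite planar graph with positive edge lengths and every $R>0$, the vertices admit a random partition into clusters of diameter at most $R$ in which each vertex is \emph{padded} with probability at least $1/2$. Here a vertex is padded if its cluster contains all vertices within distance $c_1R$ of it.

The next lemma is a Riemannian form of a theorem of Lee and Sidiropoulos on graphs of genus $g$ \cite{LeeSid}. The reduction to the planar case by cutting along geodesics is also theirs.

\begin{lemma}[Cores on a surface]\label{lem:surface-cores}
There is an absolute constant $c_2\in(0,1)$ with the following property. Let $\Sigma$ be a closed Riemannian surface whose components have genus at most $g$, let $\mu$ be a finite Borel measure on $\Sigma$, and let $R>0$. Then there are finitely many closed sets of diameter at most $4R$, at mutual distances at least $c_2R/\log(e+g)$, whose union carries at least a quarter of $\mu$.
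\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is connected of genus $g$. Triangles with minimizing geodesic sides generate $H_1(\Sigma;\Z/2)$. Choose $2g$ of them that form a basis, and let $\Gamma$ be the union of their $6g$ sides. A closed curve in $\Sigma\setminus\Gamma$ has zero intersection number mod $2$ with every class. Hence all components of $\Sigma\setminus\Gamma$ have genus zero.

On each side, mark points with spacing $R/4$, starting at an endpoint. Let $Y$ be the set of marked points. Then $\Gamma\subset\cN_{R/4}(Y)$. Since the sides are minimizing, a ball of radius $3R$ contains at most $150g$ points of $Y$. If $g\ge1$ and $\cN_{R/2}(Y)$ carries at least half of $\mu$, apply Lemma~\ref{lem:cores} to the restriction of $\mu$, with $J=150g$.

Otherwise, at least half of $\mu$ lies on $U=\Sigma\setminus\cN_{R/2}(Y)$, whose points are farther than $R/4$ from $\Gamma$. Put $\eps=c_1R/16$. Choose a finite $\eps$-dense set $V\subset U$, and push $\mu|_U$ to $V$ by a Borel nearest-point map. Join each pair of points of $V$ at distance at most $R/4$ by a minimizing geodesic. These geodesics avoid $\Gamma$, and any two meet in finitely many points and arcs. Together with $V$ they therefore form a finite planar graph. Its path metric dominates the metric of $\Sigma$, and the two agree on pairs in $V$ at distance at most $R/4$.

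Apply the Klein--Plotkin--Rao theorem at scale $R/4$, and choose a partition in which the padded points of $V$ carry at least half of the weight. Padded points of $V$ in different clusters are more than $c_1R/4$ apart in $\Sigma$. For each cluster, take the $\eps$-neighborhood of its padded points in $V$. These sets have diameter at most $R$ and mutual distances at least $c_1R/8$, and they carry a quarter of $\mu$.
\end{proof}

\begin{lemma}[Cluster slicing]\label{lem:cut}
There is an absolute constant $C_0\ge1$ with the following property. Let $\Sigma$ be as in Lemma~\ref{lem:surface-cores}, let $D$ be either $\Sigma$ or a smooth closed disc in $\Sigma$, let $E\subset D$ be compact, and let $R>0$. There is a compact smooth subsurface $P\subset\cN_R(E)$, with $\partial P$ transverse to $\partial D$, such that:
\begin{enumerate}
\item every component of $P$ has diameter at most $R$ in $\Sigma$;
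\item $\Area(P\cap E)\ge\frac14\Area(E)$;
\item $\length(\partial P\cap D)\le C_0R^{-1}\log(e+g)\Area\bigl(D\cap\cN_R(E)\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Area(E)=0$, take $P=\varnothing$. Otherwise apply Lemma~\ref{lem:surface-cores} at scale $R/8$ to the area measure on $E$, and intersect the resulting sets with $E$. We obtain cores $K_i\subset E$ of diameter at most $R/2$ and mutual distances at least $8\tau$, where
$$
  \tau=\frac{c_2R}{64\log(e+g)}\le\frac R{64}.
$$
Their union $K$ has area at least $\frac14\Area(E)$.

By \cite{Azagra}, there is a smooth function $u$ with $|du|\le2$ that differs from $\min\{d(\cdot,K),R\}$ by less than $\tau/2$. For $\tau\le t\le2\tau$ we have $K\subset\{u\le t\}\subset\cN_{3\tau}(K)$. The neighborhoods $\cN_{3\tau}(K_i)$ are disjoint and have diameter at most $R$. By the coarea formula,
$$
  \int_\tau^{2\tau}\length\bigl(D\cap u^{-1}(t)\bigr)\,dt\le2\Area\bigl(D\cap\cN_R(E)\bigr).
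$$
By Sard's theorem, we can choose $t$ regular for both $u$ and $u|_{\partial D}$ at which the integrand is at most its mean. Take $P=\{u\le t\}$ and $C_0=128/c_2$.
\end{proof}

\section{Filling loops after radial projection}\label{sec:loops}

From here through Section~\ref{sec:currents}, $X$ has asymptotic rank at most two. The rank enters only through the next lemma.

\begin{lemma}[Projected loops have subquadratic fillings]\label{lem:subquadratic}
For every $\eps>0$, the following holds for all sufficiently large $r$. If $s\ge0$ and $\gamma$ is a loop of length at most $r$ in $\{b\ge s+2r\}$, then $\FA(\pi_s\circ\gamma)\le\eps r^2$.
\end{lemma}

\begin{proof}
Suppose that $r_i\to\infty$, $s_i$ and $\gamma_i$ violate the conclusion. Parametrize $\gamma_i$ on $\partial Q$ with constant speed. Coning from a point of $\gamma_i$ extends it to a $\lambda r_i$-Lipschitz map $\varphi_i:Q\to\{b\ge s_i+r_i\}$, where $\lambda$ is absolute. Define
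$$
  \Phi_i(x,t)=\pi_{s_i+tr_i}\bigl(\varphi_i(x)\bigr),\qquad (x,t)\in Q\times[0,1].
$$
Then $b(\Phi_i(x,t))=s_i+tr_i$, and hence
$$
  |t-t'|\le r_i^{-1}d\bigl(\Phi_i(x,t),\Phi_i(x',t')\bigr)\le\lambda|x-x'|+|t-t'|.
$$
After passing to a subsequence, the pseudometrics in the middle converge uniformly. Let $\Phi:Q\times[0,1]\to Z$ be the quotient map to the metric space defined by the limit. Then $\Phi$ is Lipschitz and $Z$ is an asymptotic subset of $X$.

By (F1) and the rank hypothesis, $|d\Phi|$ is degenerate almost everywhere. The left inequality above shows that its kernel lies in $\R^2\times\{0\}$. By Fubini's theorem, we can fix $t$ such that $\Phi(\cdot,t)$ has a degenerate metric differential almost everywhere on $Q$. By Lemma~\ref{lem:discrete}(i), there is $N$ with
$$
  a_N\bigl(\Phi(\cdot,t)\bigr)+12\lambda^2/N<\eps.
$$
The quantity $a_N$ depends continuously on finitely many distances, so
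$r_i^{-2}a_N(\Phi_i(\cdot,t))\to a_N(\Phi(\cdot,t))$.
Lemma~\ref{lem:discrete}(ii) now gives $\FA(\pi_{s_i+tr_i}\circ\gamma_i)<\eps r_i^2$ for large $i$. Applying the $1$-Lipschitz map $\pi_{s_i}$ gives a contradiction.
\end{proof}

\begin{lemma}\label{lem:eta}
For every $\eta>0$, the following holds for all sufficiently large $r$. If $s\ge0$ and $\gamma$ is a loop of diameter at most $r$ in $\{b\ge s+7r\}$, then
$$
  \FA(\pi_s\circ\gamma)\le\eta r\length(\gamma).
$$
\end{lemma}

\begin{proof}
Let $\ell=\length(\gamma)$, and use Lemma~\ref{lem:subquadratic} with $\eps=\min\{\eta^2,\eta/18\}$. If $\ell\le r$, then
$$
  \FA(\pi_s\circ\gamma)\le\min\{\ell^2,\eps r^2\}\le\sqrt\eps\,r\ell.
$$
If $\ell>r$, divide $\gamma$ into at most $2\ell/r$ arcs of length at most $r$, and join their endpoints to one point of $\gamma$ by geodesics. This produces loops of length at most $3r$ in $\{b\ge s+6r\}$. Hence $\FA(\pi_s\circ\gamma)\le(2\ell/r)\,\eps(3r)^2=18\eps r\ell$.
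\end{proof}

We now improve this to a linear bound by cutting the filling disc repeatedly. For earlier uses of planar cutting in isoperimetric gap theorems, see \cite{Papasoglu,DLPS}.

\begin{proposition}[Projected loops have linear fillings]\label{prop:linear}
There is $\Lambda\ge1$ with the following property. Let $R\ge1$ and $s\ge0$, and let $\gamma$ be a loop of diameter at most $R$ in $\{b\ge s+\Lambda R\}$. Then $\pi_s\circ\gamma$ bounds, in its convex hull, a Lipschitz disc of area at most $\Lambda\length(\gamma)$.
\end{proposition}

\begin{proof}
Fix $r\ge1$ for which Lemma~\ref{lem:eta} holds with $\eta=1/(8C_0)$. Put
$$
  \Lambda=72r+1,\qquad \ell=\length(\gamma),\qquad t_0=s+72rR.
$$
We may assume $\ell>0$. For $0\le t\le t_0$, let $a(t)$ be the infimal area of a Lipschitz disc \emph{in the sphere} $\{b=t\}$ with boundary $\pi_t\circ\gamma$. The disc of Lemma~\ref{lem:homotopy}(i) for $\gamma$ lies in $\{b\ge t_0\}$, so projecting it gives $a(t_0)\le R\ell$. We claim that
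\begin{equation}\label{eq:recursion}
  a(t-9r)\le\tfrac78a(t)+r\ell\qquad(9r\le t\le t_0).
\end{equation}

\smallskip
\noindent\emph{Cutting the disc.}
Let $f:D\to\{b=t\}$ be a disc of area $A$ with boundary $\pi_t\circ\gamma$. Regard $D$ as a hemisphere of $S^2$, and extend $f$ by reflection. For $0<\delta\le r$, let $h$ and $f'$ be given by Lemma~\ref{lem:majorant}. Apply Lemma~\ref{lem:cut} with $g=0$ and $E=D$ at scale $r$.

The boundary of $P\cap D$ consists of disjoint piecewise smooth Jordan curves $c_k$, made of arcs of $\partial P$ and of $\partial D$. The loops $f'\circ c_k$ have diameter at most $r$ and lie in $\{b\ge t-r\}$. Their lengths satisfy
$$
  \sum_k\length(f'\circ c_k)\le C_0(A+\delta)/r+\ell.
$$
By Lemma~\ref{lem:eta}, the loops $\pi_{t-8r}\circ f'\circ c_k$ bound discs of total area at most $\frac18(A+\delta)+r\ell+\delta$. We take these discs in the convex hulls of the loops, so that they lie in $\{b\ge t-9r\}$.

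\smallskip
\noindent\emph{The competitor.}
Each $c_k$ bounds a subdisc of $D$, bi-Lipschitz to a round disc. The maximal such subdiscs are disjoint and cover $P\cap D$. On each of them, replace $\pi_{t-8r}\circ f'$ by the filling just chosen. The unchanged part has area at most $\frac34(A+\delta)$. Attach the image under $\pi_{t-8r}$ of the geodesic homotopy between $f'|_{\partial D}$ and $f|_{\partial D}$, and then apply $\pi_{t-9r}$. We obtain a disc in $\{b=t-9r\}$ with boundary $\pi_{t-9r}\circ\gamma$ and area at most $\frac78(A+\delta)+r\ell+2\delta$. This proves \eqref{eq:recursion}.

\smallskip
\noindent\emph{Iteration.}
Let $n=\lceil8\log R\rceil\le8R$. Then $t_0-9rn\ge s$, and
$$
  a(t_0-9rn)\le(7/8)^nR\ell+8r\ell\le(8r+1)\ell<\Lambda\ell.
$$
Apply $\pi_s$ to a disc of area less than $\Lambda\ell$, and then project to the convex hull of $\pi_s\circ\gamma$.
\end{proof}

\section{The inequality for surfaces}\label{sec:surfaces}

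\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $g$, and set
$$
  R=16\Lambda C_0\log(e+g),\qquad w=(\Lambda+1)R.
$$
We prove the following by induction on the integer $n\ge0$. If all components of a closed surface $\Sigma$ have genus at most $g$, and $f:\Sigma\to B(p,nw)$ is Lipschitz, then
\begin{equation}\label{eq:induction}
  \FV(f)\le48w\Area(f).
\end{equation}
For $n=0$ the map is constant, so let $n\ge1$. By Lemma~\ref{lem:majorant} with $D=\Sigma$ and $\delta\to0$, it suffices to prove
$$
  \FV(f)\le48w\Area_h(\Sigma)
$$
when $f:(\Sigma,h)\to B(p,nw)$ is $1$-Lipschitz.

\smallskip
\noindent\emph{Choice of the level.}
For $1\le i\le n$, let
$$
  v_i=\Area_h\{b\circ f\ge(n-i)w\}.
$$
Thus $v_n=\Area_h(\Sigma)$. Summing over layers gives, for $1\le k\le n$,
\begin{equation}\label{eq:layers}
  \int_\Sigma\bigl(b\circ f-(n-k)w\bigr)_+\,d\Area_h\le w(v_1+\dots+v_k).
\end{equation}
Suppose first that $v_{i+1}>2v_i$ for all $1\le i<n$. Then $v_1+\dots+v_n\le2v_n$. By \eqref{eq:layers} and Lemma~\ref{lem:homotopy}(iii) with $s=0$, we get $\FV(f)\le2wv_n$, as required.

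Otherwise, let $j$ be the least index with $v_{j+1}\le2v_j$. Then
\begin{equation}\label{eq:geometric}
  v_1+\dots+v_{j+1}\le4v_j.
\end{equation}
Put $s=(n-j-1)w\ge0$. By \eqref{eq:layers}, \eqref{eq:geometric} and Lemma~\ref{lem:homotopy}(iii), $f$ is homotopic to $\pi_s\circ f$ with volume at most $4wv_j$.

\smallskip
\noindent\emph{Cutting and capping.}
Apply Lemma~\ref{lem:cut} at scale $R$ to $D=\Sigma$ and $E=\{b\circ f\ge s+w\}$. The set $E$ has area $v_j$. On $\cN_R(E)$ we have $b\circ f\ge s+\Lambda R$, so $\Area_h(\cN_R(E))\le v_{j+1}\le2v_j$. The resulting subsurface $P$ satisfies
$$
  \tfrac14v_j\le\Area_h(P)\le2v_j,\qquad
  \length_h(\partial P)\le\frac{v_j}{8\Lambda}.
$$
For each component $c$ of $\partial P$, Proposition~\ref{prop:linear} applies to $f\circ c$. It gives a disc bounded by $\pi_s\circ f\circ c$ and lying in the convex hull of that loop. We call these discs \emph{caps}. Their total area is at most $v_j/8$.

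Cut $\Sigma$ along $\partial P$, and close each curve on both sides with its cap. From $\pi_s\circ f$ we obtain two Lipschitz maps of closed surfaces: $f_1$ on the capped complement of $P$, and $f_2$ on the capped copy of $P$. The trace of this surgery is a Lipschitz bordism from $\pi_s\circ f$ to $f_1\sqcup f_2$. It has volume zero, because it factors through the two-complex formed by $\Sigma$ and the caps.

\smallskip
\noindent\emph{The two remaining fillings.}
Under $f_2$, each component maps into a ball of radius $R$, since balls are convex. Also $\Area(f_2)\le3v_j$. By Lemma~\ref{lem:homotopy}(ii),
$$
  \FV(f_2)\le3Rv_j\le2wv_j.
$$
The map $f_1$ takes values in $B(p,s)$, and the components of its domain have genus at most $g$. Moreover,
$$
  \Area(f_1)\le\Area_h(\Sigma)-\tfrac14v_j+\tfrac18v_j.
$$
The induction hypothesis applies to $f_1$. Altogether,
$$
  \FV(f)\le4wv_j+2wv_j+48w\bigl(\Area_h(\Sigma)-\tfrac18v_j\bigr)=48w\Area_h(\Sigma).
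$$
This proves \eqref{eq:induction}.

\smallskip
Now let $f:\partial H\to X$ be as in the theorem. If $\Area(f)>0$, then \eqref{eq:induction} gives an extension to some three-manifold with volume at most $49w\Area(f)$. If $\Area(f)=0$, Lemma~\ref{lem:homotopy}(ii) gives one of volume zero. Lemma~\ref{lem:handlebody} converts it into an extension to $H$. Thus \eqref{eq:main} holds with $C_X=784\,C_0\Lambda(\Lambda+1)$.
\end{proof}

\section{The inequality for integral cycles}\label{sec:currents}

We use the integral currents of Ambrosio and Kirchheim \cite{AK}, including their slicing theorem, and write $\|S\|$ for the mass measure of $S$. We need the following further facts.
\begin{enumerate}[label=(C\arabic*)]
\item Integral two-cycles form a complete metric space under $\M(S-S')$, and $\Fill$ is finite and continuous on it. The latter holds because cycles in $X$ satisfy a Euclidean isoperimetric inequality \cite{WengerEuclid}.
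\item An integral one-cycle $S$ is a countable sum of loops in $\spt S$ whose lengths add up to $\M(S)$ \cite{BDP}. A Lipschitz disc defines an integral current of mass at most twice its area \cite[Section~9]{AK}.
\item A homotopy through $1$-Lipschitz maps, whose tracks have length at most $\rho$, sweeps an integral two-current $S$ of bounded support through a current of mass at most $3\rho\M(S)$ \cite[Section~2]{WengerEuclid}. Thus a two-cycle $S$ in a ball of radius $\rho$ has $\Fill(S)\le3\rho\M(S)$.
\end{enumerate}
Apply (C3) to the radial homotopy and to $S\res\{b>t-\eps\}$, for almost every $\eps>0$, and let $\eps\to0$. Since the rest of $S$ does not move, every two-cycle $S$ of bounded support satisfies
\begin{equation}\label{eq:radial}
  \Fill\bigl((\pi_{t+w})_\#S-(\pi_t)_\#S\bigr)\le3w\,\|S\|\{b\ge t\}.
\end{equation}

As in \cite{Zhang}, the cardinality bound will now come from a near-minimizer. The density argument that provides it is standard; compare \cite[Section~10]{AK} and \cite{WengerEuclid}.

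\begin{proof}[Proof of Theorem~\ref{thm:currents}]
Let $m=\M(T)$, and set
$$
  J=\max\{3,24m\},\quad R=1024\Lambda\log J,\quad w=(\Lambda+1)R,\quad\theta=256w.
$$
On integral two-cycles, consider $G(S)=\M(S)+\Fill(T-S)/\theta$. By (C1) and Ekeland's principle \cite{Ekeland}, there is a cycle $S$ with $G(S)\le G(T)=m$ such that $G(S)\le G(S')+\frac1{64}\M(S-S')$ for all cycles $S'$. In particular, $\M(S)\le m$, and every integral two-cycle $Z$ satisfies
\begin{equation}\label{eq:ekeland}
  \M(S)\le\M(S-Z)+\frac{\Fill(Z)}{\theta}+\frac{\M(Z)}{64}.
\end{equation}
We show that $S=0$. This gives $\Fill(T)\le\theta m$, which is the theorem. Assume that $S\ne0$.

\smallskip
\noindent\emph{Cardinality of a net.}
Let $x\in\spt S$ and $\beta(r)=\|S\|(B(x,r))$. For almost every $r\in(0,1)$, the cycle $\partial(S\res B(x,r))$ has mass at most $\beta'(r)$. By (C2) and Lemma~\ref{lem:homotopy}(i), it bounds a current $U$ in $B(x,r)$ with $\M(U)\le2\beta'(r)^2$. Apply \eqref{eq:ekeland} to $Z=S\res B(x,r)-U$. Since $\Fill(Z)\le3\M(Z)$, we obtain
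$$
  \beta(r)\le\M(U)+\tfrac12\bigl(\beta(r)+\M(U)\bigr).
$$
Hence $\beta\le6(\beta')^2$ almost everywhere. As $\beta$ is positive and nondecreasing, integration gives $\beta(1)\ge1/24$. A maximal subset $Y\subset\spt S$ with mutual distances greater than $2$ therefore has at most $J$ points, and $\spt S\subset\cN_2(Y)$. In particular, $\spt S$ is bounded.

\smallskip
\noindent\emph{Choice of the level.}
Let $n\ge1$ be the least integer with $\spt S\subset B(p,nw)$. Put $v_i=\|S\|\{b\ge(n-i)w\}$ for $1\le i\le n$, so that $v_1>0$. If $v_{i+1}>2v_i$ for all $i<n$, then \eqref{eq:radial} gives $\Fill(S)\le6w\M(S)$. This contradicts \eqref{eq:ekeland} with $Z=S$.

Let $j$ be the least index with $v_{j+1}\le2v_j$. Put $s=(n-j-1)w$ and $E=\{b\ge s+w\}$. The cycle $Z_0=S-(\pi_s)_\#S$ satisfies
\begin{equation}\label{eq:z0}
  \M(Z_0)\le2v_{j+1}\le4v_j,\qquad\Fill(Z_0)\le12wv_j,
\end{equation}
where the second bound follows from \eqref{eq:radial} and \eqref{eq:geometric}.

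\smallskip
\noindent\emph{Slicing around the cores.}
Apply Lemma~\ref{lem:cores} at scale $R/8$ to $Y$ and the restriction of $\|S\|$ to $E$. This is allowed because $R/16\ge2$. We obtain closed cores $K_i\subset E$ of diameter at most $R/2$ and mutual distances at least $4\tau$, where $\tau=R/(64\log J)=16\Lambda$. Their union has measure at least $v_j/2$. Their $\tau$-neighborhoods are disjoint, have diameter at most $R$, and lie in $\{b\ge s+\Lambda R\}$.

Slicing by the distance to $\bigcup_iK_i$ gives $t\in(0,\tau)$ such that the currents $S_i=S\res\cN_t(K_i)$ are integral and
$$
  \tfrac12v_j\le\sum_i\M(S_i)\le2v_j,\qquad
  \sum_i\M(\partial S_i)\le\frac{2v_j}{\tau}=\frac{v_j}{8\Lambda}.
$$
By (C2) and Proposition~\ref{prop:linear}, the cycle $(\pi_s)_\#\partial S_i$ bounds a current $U_i$ in the convex hull of $\pi_s(\spt S_i)$, with $\sum_i\M(U_i)\le v_j/4$. Each cycle $Z_i=(\pi_s)_\#S_i-U_i$, $i\ge1$, lies in a ball of radius $R$. Therefore
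\begin{equation}\label{eq:zi}
  \sum_{i\ge1}\M(Z_i)\le\tfrac94v_j,\qquad
  \sum_{i\ge1}\Fill(Z_i)\le\tfrac{27}4Rv_j\le4wv_j.
\end{equation}

Let $Z=Z_0+\sum_{i\ge1}Z_i$. Then
$$
  S-Z=(\pi_s)_\#\Bigl(S-\sum_iS_i\Bigr)+\sum_iU_i
$$
has mass at most $\M(S)-v_j/4$. By \eqref{eq:z0} and \eqref{eq:zi}, we have $\M(Z)\le7v_j$ and $\Fill(Z)\le16wv_j$. Now \eqref{eq:ekeland} gives
$$
  \tfrac14v_j\le\tfrac1{16}v_j+\tfrac7{64}v_j,
$$
which is impossible because $v_j\ge v_1>0$.
\end{proof}

\section{Optimality of the logarithm}\label{sec:sharp}

The example consists of cones over surfaces of large systole. Cones over graphs of large girth were used for a related purpose by Gromov and Kondo; see \cite{Kondo}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By Buser and Sarnak \cite{BuserSarnak}, there are closed oriented hyperbolic surfaces $(Y_i,h_i)$ of genus $g_i\to\infty$ and systole at least $\log g_i$. Put $\rho_i=(\log g_i)/(2\pi)$. The rescaled surface $(Y_i,\rho_i^{-2}h_i)$ is negatively curved and has systole at least $2\pi$, so it is $\CAT(1)$. Its Euclidean cone is therefore $\CAT(0)$ \cite[II.4.16, II.3.14]{BH}.

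Let $X_i$ be the ball of radius $\rho_i$ about the apex. Its metric is
$$
  dt^2+(t/\rho_i)^2h_i,\qquad0\le t\le\rho_i.
$$
Attach the apex of $X_i$ to the point $i$ of the ray $[0,\infty)$. The resulting space $X$ is proper and $\CAT(0)$. Let $f_i:Y_i\to X$ be the inclusion of $\{t=\rho_i\}\subset X_i$. Then
$$
  \Area(f_i)=4\pi(g_i-1),\qquad
  \Vol(X_i)=\frac{\rho_i}{3}\Area(f_i)=\frac{\log g_i}{6\pi}\Area(f_i).
$$

\smallskip
\noindent\emph{Fillings.}
Let $F:W\to X$ extend $f_i$, and compose it with the projection onto $X_i$. The composition sends $[W,\partial W]$ to a generator of $H_3(X_i,Y_i)\cong\Z$, so it is surjective. Hence $\Vol(F)\ge\Vol(X_i)$.

The space $X$ has Hausdorff dimension three, so it carries no nonzero integral four-current. Since every integral three-cycle in $X$ bounds, it carries no nonzero integral three-cycle either. The current of integration over $X_i$ is thus the only integral filling of the cycle defined by $f_i$, and its mass is $\Vol(X_i)$.

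\smallskip
\noindent\emph{The rank.}
Let $z=(t,y)\in X_i$ with $t>0$. Points of $B(z,t/2)$ have radial coordinate in $[t/2,3t/2]$ and angular distance at most $\pi/6$ from $y$. Their projections to $Y_i$ thus lie in a ball of radius $\pi\rho_i/6$. This is less than a quarter of the systole, so that ball is isometric to a ball in $\Hh^2$. Two points at radii $t_1,t_2$ and angular distance $\alpha\le\pi$ have squared distance $(t_1-t_2)^2+4t_1t_2\sin^2(\alpha/2)$. It follows that $B(z,t/2)$ embeds, with an absolute bi-Lipschitz constant, in
$$
  \R\times(t/\rho_i)\Hh^2.
$$
Since $t\le\rho_i$, the second factors are uniformly Gromov hyperbolic.

Suppose that $X$ has asymptotic rank at least three. By \cite[Proposition~3.1]{WengerRank}, some asymptotic cone of $X$ contains the unit ball of a three-dimensional normed space. The limit of the ray is isometric to a closed subset of a line, so some point of this ball lies at positive distance from it. By the preceding paragraph, a neighborhood of that point embeds bi-Lipschitz in the product of $\R$ with an $\R$-tree. Compact subsets of such a product have topological dimension at most two, a contradiction.
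\end{proof}

\end{document}
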